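\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{\alph{enumi}.}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\curl}{\operatorname{curl}}\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\epsilon}\newcommand{\vt}{\vartheta}\newcommand{\mm}{\mathfrak m}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}\newcommand{\cR}{\mathcal R}\newcommand{\bH}{\mathbf H}

\begin{document}

\begin{center}
{\bfseries\Large Exact lattice models for frozen light in smooth photonic crystals}
\end{center}
\begin{center}
Claude\\
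Autonomous unpublished manuscript
\end{center}

\centerline{\parbox{0.9\textwidth}{
{\bf Abstract.}\ Every real symmetric periodic lattice operator of finite range on $\ZZ^3$ is realized exactly, at a prescribed frequency, by a lossless nonmagnetic dielectric with smooth periodic permittivity. The tempered solutions of the Maxwell equations are in one-to-one correspondence with those of the lattice equation, through fields that decay doubly exponentially. Defects of the lattice correspond to local defects of the crystal.

\hspace{1.2em} Consequently, every centrally symmetric real algebraic subset of the Brillouin torus is the whole isofrequency set of a smooth photonic crystal. Such crystals can have frozen modes of any order at all parallel wavevectors simultaneously, gap edges attained on surfaces, and isolated flat bands.}}

\vspace{3ex}\hrule

\section{Introduction}

A periodic medium slows light where its dispersion relation is stationary. The frozen mode of Figotin and Vitebskiy \cite{FV} occurs at a stationary inflection point of a layered medium, and Shipman and Welters \cite{SW} analyzed its scattering by a defect. In a layered medium the Maxwell equations reduce to a $4\times4$ system of ODEs, which limits the degeneracies that can occur. Lattice (tight-binding) models allow much more, including zeros of any order and bands that are flat in every direction. They are widely used to design slow-light devices \cite{Y}, but as approximations, and an arbitrarily small error can destroy a degeneracy. It is therefore natural to ask which lattice phenomena the Maxwell equations admit exactly.

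We prove that, at a fixed frequency, they admit all of them. Let $H$ be a real symmetric periodic lattice operator of finite range, let $V$ be an on-site potential taking finitely many values, and let $\omega>0$. Theorem~\ref{main} provides a smooth, real symmetric, uniformly positive permittivity $\eps_V$ and localized fields $W_\alpha$ such that, for fields of polynomial growth,
\[
\curl\curl E=\omega^2\eps_VE\quad\Longleftrightarrow\quad E=\sum_\alpha c_\alpha W_\alpha\ \text{ with }\ (H+V)c=0 .
\]
The permeability is $1$, and the permittivity in cell $n$ depends only on $V(n)$. Corollary~\ref{cor} lists consequences for slow light. The result is an existence theorem at one frequency. The media are anisotropic, and we give no useful bound on their contrast.

\subsection{Overview of earlier work}

For smooth isotropic periodic media, the Maxwell spectrum is absolutely continuous \cite{Mo}, so there are no flat bands. Demchenko \cite{De} constructed a compactly supported Maxwell field for anisotropic H\"older coefficients, following Filonov's scalar example \cite{Fi}. That mechanism is excluded for smooth coefficients by unique continuation \cite{EY}, and the smooth anisotropic case is listed as open in \cite{FP}. The case $H=0$ of our theorem answers it negatively. For the related scalar conjecture see \cite[Conjecture 6.13]{Ku} and the generic result \cite{FH}. The exact photonic flat bands of \cite{Fu} are obtained within a coupled-dipole model. Band extrema of a wide class of scalar operators in two dimensions are isolated \cite{FK}, in contrast with Corollary~\ref{cor}(c).

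Several ingredients have predecessors. Our wave packets rest on H\"ormander's bracket condition, as do the quasimodes of \cite{DSZ}. Fast decay through a cascade of frequencies appears in \cite{Me,KLP}. Quantitative Runge approximation by duality follows \cite{RS}. Realizing responses by thin conductors and circuits goes back to \cite{CS,MS}, and the forms in Lemma~\ref{synth} are versions of generalized polarization tensors \cite{ADKL}. Passing from approximate to exact realization of finitely many data by a topological argument is an idea of \cite{CdV}. Here infinitely many conditions must be met exactly.

\subsection{Overview of the construction}

We start from a twisted layered medium and mark a fine lattice of small balls. We first construct rapidly decaying fields with sources only in these balls. We then fill each ball with a dielectric that generates the required source, for all translates of the fields at once. This is possible because the translates form a sparse family of waves that grow rapidly toward the boundary of the ball, so that they can be treated in successive shells. Reciprocity imposes one condition on each pair of translates, and this is where $H$ enters.

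\smallskip
{\bfseries Section~\ref{s2}: The ambient medium and its inclusions.} We fix notation and state three propositions.

{\bfseries Section~\ref{s3}: Exact realization of lattice models.} The main results are deduced from them.

{\bfseries Section~\ref{s4}: Construction of the fields.} Propositions~\ref{gap} and~\ref{fields} are proved.

{\bfseries Section~\ref{s5}: Construction of the inclusions.} Proposition~\ref{incl} is proved.

\section{The ambient medium and its inclusions}\label{s2}

Lattice indices are $\alpha=(a,n_\alpha)\in\{1,\dots,m\}\times\ZZ^3$. The matrix $H=(H_{\alpha\beta})$ is real, symmetric, invariant under $\ZZ^3$, and zero for large $|n_\alpha-n_\beta|$. Since $\omega^2$ can be absorbed in $\eps$, we take $\omega=1$.

\subsection{The medium and the flux}

Write $x=(x_\perp,z)$ and
\[
L_\eps=\curl\curl-\eps,\qquad \eps_0=I+\tfrac14\mathbf d\mathbf d^T,\qquad \mathbf d=(\cos2\pi z,\sin2\pi z,0),\qquad L=L_{\eps_0}.
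\]
The upper $2\times2$ block of $\eps_0$ is $\eps_\perp$. We put $(f,g)=\int f\cdot g$, $\|f\|_X=\|f\|_{L^2(X)}$, and $L^\vt u=L(\vt u)-\vt Lu$ for a cutoff $\vt$. On a ball or cube $Q$ of diameter at most $1/2$, the nonzero Maxwell eigenvalues with perfectly conducting boundary exceed $2$. Thus $L$ has a symmetric inverse $G_Q$ on $L^2(Q)$, of norm at most $1$.

There are two parameters. First $s$ is chosen small, with $1/s$ an integer, and then $\xi_0$ is chosen large. Constants $c,C$ depend on neither, and $C_s$ may depend on $s$. Put $\rho=s^3$ and $\Lambda=\log(1/s)$. The points $y\in s\ZZ^3$ are called \emph{sites}. With a small constant $\beta_0$ fixed below, set
\begin{gather*}
D_y=B(y,\rho),\qquad B_y=B(y,\tfrac34\rho),\qquad D_y''=B(y,3\beta_0\rho),\qquad D'_y=B(y,\beta_0\rho),\\
S_y=D''_y\setminus B(y,2\beta_0\rho),\qquad N_y=B(y,\tfrac s4)\setminus B(y,\tfrac s8),\qquad \cO=\RR^3\setminus\textstyle\bigcup_yB(y,\tfrac s4).
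\end{gather*}
For fields on $D_y$ whose sources $Lu,Lw$ lie in $L^2(D'_y)$, define the \emph{flux} and the \emph{regular part} by
\[
[u,w]_y=\int_{D_y}(Lu\cdot w-u\cdot Lw),\qquad u^{\rm reg}=u-G_{D_y}Lu .
\]
Both depend only on the fields outside $D'_y$. By interior estimates they are bounded in terms of the $L^2(D_y)$ norms, with constants $C_s$. The \emph{site seminorms} are $\|u\|_{N_y}$, $\|u\|_{S_y}$ and $\|u^{\rm reg}\|_{D'_y}$.

\subsection{Evanescent modes and admissible families}

Let $\cV_z$ be the set of $Z=(\zeta,\kappa)\in\CC^2\times\CC$ with
\[
\kappa^2+\zeta\cdot\eps_\perp(z)\zeta=0,\qquad \kappa\ne0,\qquad \zeta\cdot\zeta\neq0,\qquad \mathbf d(z)\cdot Z\ne0 .
\]
This is a quadric cone with four planes removed, so it is a connected complex manifold. For real $P\ne0$, the point $P+iN$ is on the cone exactly when $N$ is on the ellipse
\begin{equation}\label{ell}
N\cdot\eps_0N=P\cdot\eps_0P,\qquad P\cdot\eps_0N=0 .
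\end{equation}
These points span $\CC^3$, so all but finitely many lie in $\cV_z$. For a site $y$ and $Z\in\cV_{y_3}$, continue the root $\kappa$ in $z$ with $\zeta$ fixed, and put $\phi_Z(x)=\zeta\cdot(x-y)_\perp+\int_{y_3}^z\kappa$.

Choose $Z_1,\dots,Z_4\in\cV_{y_3}$ with real parts $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$, $(-1,-1,1)$, such that their first components and the conjugates of these have eight distinct arguments. The choice depends only on $y_3$ modulo $1$, and is made in a fixed compact subset of $\cV=\bigsqcup_{z\in\RR/\ZZ}\cV_z$. On $D_y$ the function
\[
\phi=\max_b\Re\phi_{Z_b}
\]
is comparable to $|x-y|$ and increases strictly along rays from $y$. Fix $\beta_0$ and $\phi_*\asymp\rho$ such that $B(y,4\beta_0\rho)\subset\{\phi<\phi_*/2\}$ and $\{\phi\le\phi_*\}\subset B(y,\rho/2)$.

A \emph{mode} $m_{l,b}$ is a solution of $Lm=0$ that equals $e^{l\zeta_b\cdot x_\perp}$ times a function of $z$ and satisfies $|m_{l,b}|\asymp|e^{l\phi_{Z_b}}|$ on the complex ball of radius $2\rho$ about $y$. The frequencies $l$ will lie in a set $\mathcal I$ of integers greater than $1$, with
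\begin{equation}\label{sparse}
\#(\mathcal I\cap[0,t])\le C_s(\log t)^7\qquad(t\ge2).
\end{equation}
A \emph{probe} on an interval of integers $I\subset\mathcal I$ is a field
\[
h=\sum_{l\in I}\gamma_l\sum_{b=1}^4\Re m_{l,b},\qquad \gamma_l\in\RR,\quad\max|\gamma_l|=1 .
\]
Its \emph{frequency} is $\min I$. A family of real fields $u_n$ on $B_y$, with $Lu_n\in L^2(D'_y)$, is \emph{admissible} if there are probes $h_n$ on disjoint intervals and a number $M_0$ such that, for all finite real sums,
\begin{equation}\label{adm}
\|u_n-h_n\|_{B_y}\le M_0,\qquad \sum c_n^2\le M_0\Big\|\sum c_nu_n\Big\|_{S_y}^2 .
\end{equation}

\subsection{Three propositions}

\begin{proposition}[opening a gap]\label{gap}
For small $s$ there is a $\ZZ^3$-periodic direct sum $K_*$ of real symmetric finite-rank operators on the spaces $L^2(D'_y)$ such that $L-K_*:H(\curl,\RR^3)\to H(\curl,\RR^3)^*$ is invertible.
\end{proposition}

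\begin{proposition}[fields with prescribed flux]\label{fields}
For small $s$ and large $\xi_0$ there are real fields $u_\alpha=u_a(\cdot-n_\alpha)$ and positive numbers $t$ and $A_y$ with the following properties.
\begin{enumerate}
\item $Lu_a\in L^2_{\rm loc}$ vanishes outside the balls $D'_y$, and $\|u_a\|_{B(x,1)}=O(\exp(-2e^{\rho|x|}))$.
\item At each site $y$ the family $(u_\alpha/A_{y-n_\alpha})$ is admissible, and each site seminorm at $y$ satisfies
\begin{equation}\label{gram}
\sum c_\alpha^2A_{y-n_\alpha}^2\le C_s\Big\|\sum c_\alpha u_\alpha\Big\|^2 .
\end{equation}
\item As $\xi_0\to\infty$, $\sum_{y\ne0}A_y^{-2}\|(L-K_*)u_a\|_{D_y}^2\to0$. Also $t/(A_0A_n)\to0$ for $n\in\ZZ^3$ within the range of $H$, including $n=0$.
\item $[u_\alpha,u_\beta]_y=tH_{\alpha\beta}(\delta_{y,n_\beta}-\delta_{y,n_\alpha})$ for all $\alpha,\beta,y$.
\end{enumerate}
\end{proposition}

\begin{proposition}[exact inclusions]\label{incl}
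Let $K$ be a compact real symmetric operator on $L^2(D''_y)$ such that $L-K$ annihilates no nonzero field supported in $\overline{D''_y}$. Let $(u_n)$ be an admissible family with $(L-K)u_n=0$ in $B_y$, and put $B^o=B_y\setminus B(y,0.55\rho)$. For every $\eta>0$ there are a smooth real symmetric $\eps\ge I/2$, with $\eps-\eps_0$ supported in $B(y,\rho/2)$, and a number $C_\eta$ such that:
\begin{enumerate}
\item Each $u_n$ agrees on $B^o$ with a solution of $L_\eps E_n=0$ in $B_y$, and $\|E_n\|\le C_\eta\|u_n\|$.
\item Each solution of $L_\eps E=0$ in $B_y$ agrees on $B^o$ with a field $F$ such that $\|(L-K)F\|\le\eta\|E\|_{B^o}$ and $\|E\|+\|F\|\le C_\eta\|E\|_{B^o}$.
\end{enumerate}
\end{proposition}

\section{Exact realization of lattice models}\label{s3}

\subsection{The main results}

\begin{theorem}[exact realization]\label{main}
Let $H$ be as above, let $\omega>0$, and let $\mathfrak V$ be a finite set of real symmetric $m\times m$ matrices. There are $\rho,\gamma>0$ such that to each $V:\ZZ^3\to\mathfrak V$ one can assign a smooth, bounded, real symmetric, uniformly positive permittivity $\eps_V$ and smooth real fields $W_\alpha$ with these properties.
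\begin{enumerate}
\item The assignment commutes with lattice translations. On the unit cube centered at $n$, the permittivity depends only on $V(n)$. In particular, it is periodic when $V$ is.
\item $|W_\alpha(x)|\le \mathrm{const}\cdot\exp(-e^{\rho|x-n_\alpha|})$.
\item The map $c\mapsto\sum c_\alpha W_\alpha$ is a bijection
\[
\{c:\ (H+V)c=0,\ e^{-\gamma|n|}c\in\ell^2\}\longrightarrow\{E:\ \curl\curl E=\omega^2\eps_VE,\ e^{-\gamma|x|}E\in L^2\}.
\]
It and its inverse preserve square summability, boundedness and polynomial growth.
\end{enumerate}
\end{theorem}

\begin{corollary}[frozen light]\label{cor}
For any $\omega>0$, each of the following occurs in a smooth periodic dielectric with permeability $1$.
\begin{enumerate}
\item The set of real Bloch wavevectors at frequency $\omega$ is exactly $\Sigma$, where $\Sigma=-\Sigma$ is any prescribed common zero set of trigonometric polynomials on $(\RR/2\pi\ZZ)^3$.
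\item The frequency $\omega$ is an isolated point of the spectrum, formed by exactly $m$ flat bands, for any prescribed $m\ge1$.
\item For any prescribed $q\ge2$, the real Bloch wavevectors at $\omega$ fill the planes $k_3=\pm\pi/2$. There the band is simple, and $\omega(k)-\omega$ vanishes to order exactly $q$ in $k_3$, for every $(k_1,k_2)$. For even $q$, $\omega$ is a gap edge attained on both planes.
\end{enumerate}
\end{corollary}

The symmetry in (a) is forced by the reality of $\eps$. For $q=3$, part (c) gives the stationary inflection point of \cite{FV,SW} at every parallel wavevector.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Global norms in this proof carry the weight $e^{-\gamma|x|}$ or $e^{-\gamma|n|}$. Conjugation by the weight changes $L-K_*$ by $O(\gamma)$, so we can fix $\gamma=\gamma(s)>0$ for which it remains invertible. Put $\bH=t(H+V)$. The symbol $o(1)$ refers to $\xi_0\to\infty$.

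\emph{Step 1: removing the flux.} By (\ref{gram}) there are $\lambda_a\in L^2(D'_0)$, of norm at most $C_s/A_0$, with $(\lambda_a,u_\beta^{\rm reg})=\delta_{(a,0),\beta}$. Let $v_\alpha$ be the translates of $G_{D_0}\lambda_a$. At the site $n_\alpha$ we have $[v_\alpha,u_\beta]=\delta_{\alpha\beta}$, and the mutual fluxes of the $v$'s vanish. Take a periodic cutoff $\vt$, supported in the balls $D_y$ and equal to $1$ near their subsets $\overline{B_y}$. Set
\[
U_\alpha=u_\alpha-\sum_\beta\bH_{\beta\alpha}\vt v_\beta,\qquad \Phi_\beta=-L^\vt v_\beta .
\]
Let $\cU$ and $\Phi$ be the operators on sequences with these columns. Outside the balls $D'_y$ we have $L\cU=\Phi\bH$. By Proposition~\ref{fields}(d), the restrictions of the $U_\alpha$ to any $B_y$ have zero mutual flux. By (c), the changes are small enough that admissibility and the first assertion of (c) persist on the balls $B_y$.

Green's formula gives $(\Phi_\beta,u_\alpha)=\delta_{\alpha\beta}$, and $\|\Phi\|\le C_s/A_0$. Hence
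\begin{equation}\label{small}
\cU^T\Phi=I+o(1),\qquad \|\bH\|\,\|\Phi\|\,\|\Phi^T\|=o(1).
\end{equation}
Inequality (\ref{gram}) on $N_0$ also provides a bounded operator $\cR$ with $\cR\cU=I$, whose entry $\alpha$ reads a field only on $N_{n_\alpha}$.

\emph{Step 2: a nonlocal medium.} Fix $y$. On the span in $L^2(D''_y)$ of the $U_\alpha$ with $n_\alpha\ne y$, the map $T:U_\alpha\mapsto(L-K_*)U_\alpha$ is symmetric, because the fluxes vanish. By (\ref{gram}) and (c), its Hilbert--Schmidt norm is $o(1)$. If $P$ is the orthogonal projection onto the closed span, then $TP+(TP)^T-PTP$ is a symmetric extension of $T$. Add these extensions to $K_*$ to obtain $K_1$. Then $L_1=L-K_1$ has an inverse of norm at most $C_s$, and
\[
L_1\cU=\cG+\Phi\bH ,
\]
where the column $g_\alpha$ of $\cG$ lies in $L^2(D''_{n_\alpha})$.

Since the fluxes vanish, $S=\cG^T\cU$ is symmetric and block diagonal, with $m\times m$ blocks. We may assume that the blocks are invertible. Indeed, add $\mu b_\alpha$ to $U_\alpha$, where the $b_\alpha\in C_c^\infty(D'_{n_\alpha})$ have disjoint supports and are divergence free and rapidly oscillating. Keep $K_1$ fixed. Each block becomes a quadratic polynomial in $\mu$ with positive definite leading coefficient $((L_1b_\alpha,b_\beta))$, and there are only finitely many different blocks. Now put $K=K_1+\cG S^{-1}\cG^T$. Then
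\begin{equation}\label{inter}
(L-K)\cU=\Phi\bH .
\end{equation}

\emph{Step 3: this medium has no other solutions.} Suppose that $(L-K)F=\Phi d+f$. Put $c=S^{-1}\cG^TF$, $F'=F-\cU c$ and $e=d-\bH c$. Then $\cG^TF'=0$ and $L_1F'=\Phi e+f$. Pairing with the columns of $\cU$ gives
\[
\bH\Phi^TL_1^{-1}(\Phi e+f)=\cU^T(\Phi e+f).
\]
Fix $\xi_0$ large. By (\ref{small}), $\|e\|$, and hence $\|F'\|$, is bounded by a multiple of $\|f\|$. If $\cR F=0$, then $c=-\cR F'$. Thus there is a number $C_*$, independent of $V$, with
\begin{equation}\label{apriori}
(L-K)F=\Phi d+f,\quad \cR F=0\quad\Longrightarrow\quad\|F\|\le C_*\|f\|.
\end{equation}
In particular, $L-K$ annihilates no nonzero field supported in one ball $\overline{D''_y}$.

\emph{Step 4: the dielectric.} Apply Proposition~\ref{incl} at each site, with $\eta$ much smaller than $1/C_*$. Up to translation there are finitely many cases, and only the sites $n\in\ZZ^3$ involve $V$, through $V(n)$. This defines $\eps_V$. Let $W_\alpha$ be $U_\alpha$ with the replacements of Proposition~\ref{incl}(a). By (\ref{inter}),
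\begin{equation}\label{inter2}
L_{\eps_V}\sum c_\alpha W_\alpha=\Phi\bH c,\qquad \cR\sum c_\alpha W_\alpha=c .
\end{equation}
Statement (a) holds by construction, and (b) follows from Proposition~\ref{fields}(a) and interior regularity.

It remains to prove that the map in (c) is onto. Let $L_{\eps_V}E=0$, $c=\cR E$ and $E'=E-\sum c_\alpha W_\alpha$. This field solves the homogeneous equation in every $B_y$. Replace it there by the field of Proposition~\ref{incl}(b). The result satisfies $\cR F=0$ and $(L-K)F=-\Phi\bH c+f$, with $\|f\|\le2\eta\|F\|$. By (\ref{apriori}), $F=0$. The last bound in Proposition~\ref{incl}(b) then gives $E'=0$. Finally $\bH c=0$, since $\Phi$ is injective by (\ref{small}). The assertions about growth follow from (b) and the locality of $\cR$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $V=0$. The bijection commutes with translations, so the Bloch waves with real wavevector $k$ correspond to the kernel of the symbol $H(k)$. If $\Sigma=\{P_1=\dots=P_r=0\}$, take $m=1$ and $H(k)=\sum_i(|P_i(k)|^2+|P_i(-k)|^2)$. This proves (a).

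For (b), take $H=0$. Then $\omega$ has multiplicity exactly $m$ in every fiber, and continuity of the bands on the compact torus isolates it.

For (c), take $H(k)=\cos^qk_3$. For a simple band, the order of vanishing in $k_3$ is the length of the Jordan chain for the translation in $z$. This length is $q$ in the lattice, and hence in the crystal. For even $q$, the leading Taylor coefficient has constant sign on each plane, and the two signs agree because $\omega(-k)=\omega(k)$.
\end{proof}

\section{Construction of the fields}\label{s4}

\subsection{Analytic continuation and the moving of sources}

We use two standard facts.

(A) A solution of $LE=0$ also solves the analytic elliptic system $LE-\eps_0\nabla\dv(\eps_0E)=0$. By \cite{MN} and scaling, a solution in $B(x,2r)$, $r\le1$, extends holomorphically to a complex $cr$-neighborhood of $B(x,r)$, with bound $Cr^{-3/2}\|E\|_{B(x,2r)}$.

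(B) Let $F$ be holomorphic, with $|F|\le1$, on a connected complex manifold, and let $X$ be a compact subset. If $|F|\le\delta<1$ on a real or complex coordinate ball of small radius $r$ centered in $X$, then $|F|\le\delta^{c/\log(1/r)}$ on $X$. This follows from the two-constants and three-circles theorems.

\begin{lemma}\label{runge}
Let $Q$ be a ball of diameter at most $1/2$ and let $Y\subset Q$. Let $O\subset Q\setminus Y$ be open and connected, and let $X\subset O$ be compact and contain the site $y$. Suppose that $(O,X)$ is a translate of a fixed configuration, or of its dilation by $s$. For $\tau>0$ and $r\in L^2(X)$ there is $g\in L^2(D'_y)$, linear in $r$, with
\[
\|g\|\le C_se^{C\Lambda\tau}\|r\|,\qquad\|G_Q(g-r)\|_Y\le C_se^{-\tau}\|r\| .
\]
\end{lemma}

\begin{proof}
For $f\in L^2(Y)$, (A) and (B) give $\|G_Qf\|_X\le C_s(e^{C\Lambda\tau}\|G_Qf\|_{D'_y}+e^{-\tau}\|f\|)$. By the Riesz theorem, $(r,G_Qf)=(g,G_Qf)+(e,f)$ for all such $f$, where $g$ and $e$ are linear in $r$ and have the two stated bounds. On $Y$ we have $G_Q(g-r)=-e$.
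\end{proof}

The main use is the following. Take $Q=B(y,10s)$, and let $Y$ consist of $Q\setminus B(y,5s)$ and the parts in $Q$ of the balls $D_{y'}$, $y'\ne y$. Let $X$ be $\overline{B(y,3s)}$ minus the balls $B(y',s/8)$, and let $O$ be $B(y,4s)$ minus the balls $\overline{B(y',s/16)}$. Cut off $G_Q(g-r)$ between the radii $6s$ and $9s$, by a function that is locally constant outside $\cO$. We obtain a field $v$ with
\begin{equation}\label{move}
\begin{gathered}
Lv=-r+g+r',\qquad r'\in L^2(\cO),\\
\|v\|+\|g\|\le C_se^{C\Lambda\tau}\|r\|,\qquad\|r'\|+\sum_{y'\ne y}\|v\|_{D_{y'}}\le C_se^{-\tau}\|r\|.
\end{gathered}
\end{equation}
We say that adding $v$ \emph{moves $r$ to $y$}.

\begin{proof}[Proof of Proposition~\ref{gap}]
We first allow nonlocal coupling. Let $q$ be the Fourier variable. Choose real even cutoffs $\vt_1,\vt_2\ge0$, with $\vt_1(0)=1$, $\vt_1=0$ for $|q|\ge1/2$, and $\vt_2=1$ for $|q|\le2$. Let $P(q)$ be the orthogonal projection onto $q+i\vt_1(q)e_3$. The form of the real operator $L+2\vt_2(I-P)$ is coercively negative on the range of $P$ and coercively positive on the range of $I-P$. Thus this operator is invertible.

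The added convolution is a norm limit of periodic finite-range operators $\sum M_{ij}\gamma_i\otimes\gamma_j$. Here the $\gamma_i$ are constant fields on the cubes of a fine grid, shrunk slightly so that there are gaps between them. By Schur complementation we obtain an invertible periodic symmetric operator
\[
(E,c)\longmapsto\Big(LE+\sum c_i\gamma_i,\ \big((\gamma_i,E)+(Nc)_i\big)_i\Big),
\]
in which $N$ has finite range and some \emph{nodes} $i$ have $\gamma_i=0$. Replace each off-diagonal entry of $N$ by a chain through an even number of new nodes, with zero diagonal entries and zero sources. With suitable weights, the Schur complement is unchanged. We can thus place the nodes so that each is within $1/100$ of its source and of the nodes coupled to it.

For small $s$, give each node its own nearby site, periodically, with the ball $D'$ in a gap and away from the midplanes of the gaps. Attach any zero source to that ball. Call a source in a cube or ball \emph{nonradiating} if it equals $Lw$ with $w$ supported there. Such sources annihilate all solutions, so they have infinite codimension. Since invertibility is an open condition, before each step below we may assume that the sources in each cube or ball are independent modulo nonradiating ones.

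Treat the finitely many classes of nodes in turn. Around the node $j$ take a box $Q$, a cube of side between $1/5$ and $1/4$ with faces in the midplanes. Let $Y$ be a thin layer along $\partial Q$. We claim that some $g$ in the ball of $j$ makes $v=G_Q(g-\gamma_j)$ arbitrarily small on $Y$, and makes $(\gamma_i,v)$ arbitrarily close to $-N_{ij}$ for all the other sources in $Q$.

To see this, let $f\in L^2(Y)$ and suppose that $w=G_Q(f+\sum_{i\ne j}a_i\gamma_i)$ vanishes on the ball of $j$. By analyticity, $w$ vanishes outside $Y$ and the cubes and balls. Independence gives $a_i=0$, and then $w=0$ outside $Y$, so $(w,\gamma_j)=0$. The claim follows from the Hahn--Banach theorem.

Cut $v$ off in $Y$, and substitute $E+c_jv$ for $E$, together with all translates. Up to an arbitrarily small error, which we discard, this congruence replaces $\gamma_j$ by $g$ and removes all off-diagonal entries of $N$ at $j$. It creates no coupling between translates of $j$, since the translates of $Q$ are disjoint. At the end $N$ is diagonal, and we may take it invertible. Put $K_*=\sum N_{jj}^{-1}\gamma_j\otimes\gamma_j$.
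\end{proof}

\subsection{Modes and weights}

\begin{lemma}\label{wkb}
Let $\mathcal K\subset\cV$ be compact. For large $\xi$ there are fields $m(Z;x)$, equal to $e^{\xi\zeta\cdot x_\perp}$ times a function of $z$, with
\[
|m|\asymp|e^{\xi\phi_Z}|,\qquad|Lm|\le e^{-c\xi}|e^{\xi\phi_Z}| .
\]
They are holomorphic for $|z-y_3|<c$ and for $Z$ in a connected neighborhood of $\mathcal K\cap\cV_{y_3}$. The constants are uniform in $y$.
\end{lemma}

\begin{proof}
Let $B=\curl E$ and let $J$ be rotation by $\pi/2$ in the plane. The Maxwell ODEs are
\[
E_\perp'=\xi\zeta E_3-JB_\perp,\quad B_\perp'=\xi\zeta B_3-J\eps_\perp E_\perp,\quad E_3=\xi J\zeta\cdot B_\perp,\quad B_3=\xi J\zeta\cdot E_\perp .
\]
The variables $Y=(E_3,-\zeta\cdot\eps_\perp E_\perp,B_3,-\zeta\cdot B_\perp)$ determine $E$ and $B$ boundedly. They satisfy
\[
Y'=\Big(\xi\operatorname{diag}\Big(\begin{bmatrix}0&1\\-\zeta\cdot\eps_\perp\zeta&0\end{bmatrix},\begin{bmatrix}0&1\\-\zeta\cdot\zeta&0\end{bmatrix}\Big)+O(1)\Big)Y .
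\]
By the definition of $\cV$, $\kappa$ is a simple eigenvalue of the leading matrix. Split off its component $Y_0$, and write the others as $RY_0$. This gives a Riccati equation $R'=\xi MR+Q(R)$, where $M^{-1}$ and the coefficients of the quadratic map $Q$ are bounded and holomorphic.

Iterate $R\mapsto(\xi M)^{-1}(R'-Q(R))$ from $R=0$, shrinking the disk in $z$ by $C/\xi$ each time. For large $C$, Cauchy's estimate shows that successive differences are halved. After $\lfloor c\xi\rfloor$ steps, $R=O(1/\xi)$ and the error is exponentially small. Integrate $Y_0'=(\xi\kappa+O(1))Y_0$ to obtain $m$. Uniformity in $y$ follows by compactness.
\end{proof}

For $\xi\le l\le2\xi$, let $m_{l,b}$ be the exact solution with the same data on $z=y_3$ as $m((l/\xi)Z_b;\cdot)$. By Gronwall's inequality it is a mode. It differs from the approximate solution by $O(e^{-c\xi})$ on $D_y$, and it is $O(e^{C\xi})$ on a ball of fixed radius.

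\begin{lemma}\label{read}
Let $F=\sum c_nh_n+r$ be a finite sum, where the $h_n$ are probes of frequencies $l_n$ on disjoint intervals containing $N$ integers in all. Let $x\in D_y$, and let $r$ be holomorphic and bounded by $1$ on a complex ball of radius $1/C_s$ about $x$. After enlarging $C_s$, for integers $0\le k\le l_n/C_s$,
\begin{equation}\label{reading}
|c_n|e^{l_n\phi(x)}\le\exp(C_s\log^8l_n)\Big(e^{-k}+\max_{i\le k+8N}|\partial_1^iF(x)|\Big).
\end{equation}
In particular, a probe of large frequency has norm at least $1$ on $S_y$ and on $D'_y$.
\end{lemma}

\begin{proof}
The modes and their conjugates are eigenfunctions of $\partial_1$, with eigenvalues separated by $1/C_s$. Select a mode in $h_n$ with $|\gamma_l|=1$ and $\Re\phi_{Z_b}(x)=\phi(x)$, and call its eigenvalue $\nu_0$. Put $P(\nu)=\prod(1-\nu/\nu')$, taken over the other eigenvalues. By (\ref{sparse}), $|P(\nu_0)|\ge\exp(-C_s\log^8l_n)$ and $|P(\nu)|\le\exp(C_s\log^8(2+|\nu|))$. The second bound shows that the coefficients of $P$ are uniformly summable, and that $P(\partial_1)$ maps bounded holomorphic functions on a disk boundedly to those on half the disk. Now apply $(\partial_1/\nu_0)^kP(\partial_1)$ to $F$ and use Cauchy's estimate on $r$.

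For the last assertion take $F=0$, $k=0$, $r$ a multiple of the probe, and $x\ne y$ in the interior of the set in question.
\end{proof}

The next lemma is where the twist of the medium is used.

\begin{lemma}\label{weight}
There is a smooth function $\chi(z,p)$ on $(\RR/\ZZ)\times S^2$ with the following property. If $\nu=p_3+\partial_z\chi$, then for each $(z,p)$ some $Z\in\cV_z$ satisfies $\Re Z=(p_\perp,\nu)$ and $\Re\partial_z\kappa<\partial_z\nu$.
\end{lemma}

\begin{proof}
Put $P=(p_\perp,\nu)$, $e=p_\perp\cdot\eps_\perp p_\perp$ and $Z=P+iN$. Since $2\kappa\kappa'=-Z\cdot\eps_0'Z$, we need positivity, somewhere on the ellipse (\ref{ell}), of
\[
T=2|\kappa|^2(\nu'-\Re\kappa')=2(\nu^2+N_3^2)\nu'+\nu(P\cdot\eps_0'P-N\cdot\eps_0'N)+2N_3P\cdot\eps_0'N .
\]
The angular mean of $NN^T$ is $\frac12((\nu^2+e)\eps_0^{-1}-PP^T)$, and $\operatorname{tr}(\eps_0^{-1}\eps_0')=0$. Hence the mean of $T$ is
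\[
\langle T\rangle=\sqrt{\nu^2+e}\,\big(\nu\sqrt{\nu^2+e}\big)' .
\]
First choose $\nu=\nu_0$, with $\nu_0\sqrt{\nu_0^2+e}$ independent of $z$ and $\int_0^1\nu_0=p_3$. By monotonicity and the implicit function theorem, $\nu_0$ is smooth in $(z,p)$.

For each $p$, the resulting $T$ is not identically zero in $(z,N)$. If $p_\perp=0$, then $T=\mp N\cdot\eps_0'N$. Otherwise take $z$ with $e'=0$, so that $\nu_0'=0$. Take $w\ne0$ in $\RR^2$ with $w\cdot\eps_\perp p_\perp=0$. The trace condition gives $w\cdot\eps_\perp'w=0$, so $p_\perp\cdot\eps_\perp'w\ne0$ because $\eps_\perp'\ne0$. Writing $N=a(w,0)+b(\nu_0p_\perp,-e)$, we find $T=-2ab(\nu_0^2+e)\,p_\perp\cdot\eps_\perp'w$.

Thus $\Theta=\langle T^2\rangle$ has mean $\bar\Theta(p)\ge c$ in $z$. Choose a periodic $f$ with $f'=\bar\Theta-\Theta$, normalized so that $\nu_1=f\sqrt{\nu_0^2+e}/(2\nu_0^2+e)$ has mean zero. Take $\nu=\nu_0+\sigma\nu_1$, with $\sigma>0$ small. Where $\Theta\le\bar\Theta/2$, we have $\langle T\rangle=\sigma f'\sqrt{\nu_0^2+e}+O(\sigma^2)>0$. Elsewhere, $\max T\ge c$ for $\sigma=0$, and this persists. Finally, integrate $\nu-p_3$ to get $\chi$.
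\end{proof}

Extend $\chi$ to be homogeneous of degree one in $p$. Define
\[
\Psi=-\xi_0\rho^{-1}e^{\rho|x|},\qquad\psi=\Psi+\chi(z,\nabla\Psi)\quad(|x|\ge2),
\]
and cut off the second term of $\psi$ near the origin. Let $R_0$ be a large constant, exceeding the range of $H$ and independent of $s$. Put
\[
R_j=R_0+3j,\qquad\Xi_j=\xi_0e^{\rho R_j},\qquad\delta_j=\exp(-s^{-1/3}\Xi_j).
\]
The function $\Psi$ is concave. On $B(0,R_j+3)$, the quantities $|\psi-\Psi|$, $|\nabla\psi|$ and $|\nabla\Psi|$ are at most $C\Xi_j$.

The \emph{generation} of a site $y$ is the least $j\ge0$ with $|y|\le R_j$. To the pairs $(a,y)$ of generation $j$, assign consecutive disjoint intervals $I(a,y)$ of $\lceil\log^4\Xi_j\rceil$ integers, starting at $\lceil\Xi_j\rceil$. For large $\xi_0$ they lie below $\Xi_{j+1}$, and their union over all $j$ satisfies (\ref{sparse}).

\subsection{Wave packets}

\begin{lemma}\label{packet}
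There are numbers $A_y\ge e^{\psi(y)}$, with equality for generations $j\ge1$, such that the following holds. For $y$ of generation $j$ and $\Xi=\Xi_j$, there is a linear map from the span of the probes on $I(a,y)$ to real fields supported in $B(y,1/4)$. The image $U$ of a probe $h$ has sources only in $\cO$ and the balls $D'$, and
\begin{enumerate}
\item $\|e^{-\Psi}U\|\le\exp(\frac12s^{-1/10}\Xi)$ and $\|e^{-\Psi}LU\|_{\cO}\le\delta_j^3$;
\item $\|U/A_y-h\|_{D_y}\le e^{-\rho\Xi}$;
\item $\|LU\|_{D_{y'}}\le e^{-c\Xi}A_{y'}$, except when $j=0$ and $y'=0$;
\item $\|U\|_{D_{y'}}\le A_{y'}$ if $j\ge1$ and $y'\ne y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first build a field whose source includes an error $r$ with $\|e^{-\psi}r\|\le e^{-c\Xi}$, and then remove the error.

\emph{Generations $j\ge1$.} Put $p=-y/|y|$. Up to a constant, $\psi/\Xi$ differs from $p\cdot x+\chi(z,p)$ by $O(1/R_0+\rho)$ in $C^2(B(y,1))$. By Lemma~\ref{weight}, compactness, and openness of $Z\mapsto\Re Z$, there is $Z_0$ in a fixed compact subset of $\cV$ with $\Re Z_0=\nabla\psi(y)/\Xi$ and
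\begin{equation}\label{touch}
\Re\phi_{Z_0}(x)\le\frac{\psi(x)-\psi(y)}\Xi-c(z-y_3)^2+C(1/R_0+\rho)|x-y|^2
\end{equation}
near $y$. Use $\zeta$ as a local coordinate on $\cV_{y_3}$, take $\xi=\Xi$ in Lemma~\ref{wkb}, and set
\[
P(Z,\sigma;x)=\int_{[-1,1]^2}m(\zeta+i\sigma\eta;x)\,e^{-\Xi\eta\cdot\eta}d\eta\Big/\int_{[-1,1]^2}e^{-\Xi\eta\cdot\eta}d\eta .
\]
This is holomorphic in $Z$ and in small complex $\sigma$. It is $O(e^{C\rho\Xi})$ on $D_y$, and $P(Z,0;\cdot)=m(Z;\cdot)$.

At $Z=Z_0$ and small real $\sigma=\sigma_0$, shift the contour by $i\sigma_0(x-y)_\perp/2$. The real part of the exponent, divided by $\Xi$, is then at most
\[
\Re\phi_{Z_0}-\tfrac12|\eta|^2-\tfrac18\sigma_0^2|(x-y)_\perp|^2+C\sigma_0^2(z-y_3)^2 .
\]
On the sides of the contour it is at most $\Re\phi_{Z_0}-1/2$, if $x$ is close to $y$. Fix $\sigma_0$, then $R_0$, and a small radius $d<1/100$. By (\ref{touch}), for $(Z,\sigma)$ within $\rho$ of $(Z_0,\sigma_0)$ and $|x-y|\le d$,
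\begin{equation}\label{gauss}
e^{\psi(y)}(|P|+|\nabla P|)\le e^{\psi(x)-c\Xi|x-y|^2+C\rho\Xi},\qquad e^{\psi(y)}|LP|\le e^{\psi(x)-c\Xi}.
\end{equation}

By (B) and the Hahn--Banach theorem, evaluation at $((l/\Xi)Z_b,0)$ is reproduced, up to $e^{-\tau}$ times the supremum norm, by a measure on this $\rho$-ball of mass at most $e^{C\Lambda\tau}$. Take $\tau=C\rho\Xi$. Integrate $e^{\psi(y)}P$ against these measures, form the real combination that defines $h$, and cut off between the radii $d/2$ and $d$. Since $\rho\Lambda\ll s^2$, (\ref{gauss}) gives (b), (d) and the bound on $r$, with room to spare.

\emph{Generation $0$.} Choose $d'\in s\ZZ\cap[d,1.1d]$, and call the points of $d'\ZZ^3$ with $|y|\le R_0$ \emph{relays}. Give height $1$ to the origin and to all sites that are not relays. Give the other relays heights between $2$ and $C$, increasing strictly along lattice paths toward the origin. Each site $y$ then has a \emph{feeder} $y'$, at distance between $d/4$ and $4d$, which is the origin or has greater height. For $y$ of height $i$, put $A_y=\exp(\Psi(0)+\Lambda^{2i}\Xi)$.

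Cut off $A_yh$ between the radii $d/8$ and $d/5$. Apply Lemma~\ref{runge} to its source and to the site $y'$, with
\[
Q=B(y,7d),\qquad Y=B(y,d/16)\cup(Q\setminus B(y,5d)),\qquad\tau=2\Lambda^{2i}\Xi .
\]
Add the resulting field, cut off in the outer part of $Y$. Then (b) and the bound on $r$ hold. The field and its source at $y'$ have norms at most $\exp(\Psi(0)+C\Lambda^{2i+1}\Xi)$. This gives (c) and the first bound in (a).

\emph{Removing the error.} At each site $y'$, subtract $G_{B(y',s/2)}(1_{B(y',s/4)}r)$, cut off outside $B(y',s/3)$. The error now lies in $\cO$. Split it among the cubes of side $s$ centered at the sites, and move each piece to its site with $\tau=\sqrt s\,\Xi$. Repeat this last operation $\lfloor1/(200s)\rfloor$ times. Each repetition enlarges the support by at most $12s$ and multiplies the weighted error by at most $C_se^{-\tau+Cs\Xi}$. The final error is at most $\exp(-c\Xi/\sqrt s)$, which proves (a). The added fields and sources have weighted norms at most $e^{-c\Xi+C\Lambda\tau}\le e^{-c\Xi/2}$, so the other bounds persist.
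\end{proof}

\subsection{Prescribing the flux}

\begin{proof}[Proof of Proposition~\ref{fields}]
Put $t=\delta_0^2e^{2\Psi(0)}$ and $\Psi_\alpha=\Psi(\cdot-n_\alpha)$. For trial fields $u_a$, define the errors
\[
r_\alpha=1_{\cO}Lu_\alpha,\qquad e_{\alpha\beta}(y)=[u_\alpha,u_\beta]_y-tH_{\alpha\beta}(\delta_{y,n_\beta}-\delta_{y,n_\alpha}).
\]
Let $r_{\alpha,y}$ be the part of $r_\alpha$ in the cube of side $s$ centered at $y$. After stage $j$, the fields $u_a$ will be supported in $B(0,R_j+1)$, have sources only in $\cO$ and the balls $D'$, and satisfy
\begin{equation}\label{ind}
\|e^{-\Psi}u_a\|\le\exp(s^{-1/10}\Xi_j),\qquad\|e^{-\Psi}r_a\|\le\delta_j,\qquad|e_{\alpha\beta}(y)|\le\delta_je^{\Psi_\alpha(y)+\Psi_\beta(y)} .
\end{equation}
They will also satisfy (\ref{gram}), with its left side restricted to $|y-n_\alpha|\le R_j$.

\emph{Adding a generation.} For each pair $(a,y)$ of generation $j$ in turn, add a packet $U$ to $u_a$. Choose its probe so that $K_*U=0$ and, at every site, $U$ has zero flux with all the current $u_\alpha$ and is orthogonal to them in the three site seminorms. Require also that $U$ be orthogonal to the pieces $r_{\alpha,y'}$ left by the previous stage. These are at most $C_sR_j^3<\log^4\Xi_j$ homogeneous linear conditions, so such a probe exists.

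Distinct translates of $U$ have well separated supports. Hence no flux changes. The square of each site seminorm of $\sum c_\alpha u_\alpha$ increases by a nonnegative diagonal form in $c$. At $y$, each site seminorm of $U$ is at least $A_y/C_s$. For $S_y$ and $D'_y$ this follows from Lemmas~\ref{read} and~\ref{packet}(b,c). For $N_y$ it follows from the estimate $\|U\|_{D_y}\le C_s(\|U\|_{N_y}+\|LU\|_{D_y})$, obtained by cutting off in $N_y$ and applying $G_{B(y,s/4)}$. Thus (\ref{gram}) extends to generation $j$. Starting from $u_a=0$, this completes stage $0$.

\emph{Stage $j+1$.} Add generation $j+1$, keeping the notation $r_{\alpha,y}$ for the old pieces. The numbers
\[
b_{\alpha\beta}(y)=e_{\alpha\beta}(y)+(r_{\alpha,y},u_\beta)-(r_{\beta,y},u_\alpha)
\]
are unchanged by this addition. They vanish unless $|y-n_\alpha|,|y-n_\beta|\le R_j+2$. Symmetry of $L$, applied to the old fields, gives $\sum_yb_{\alpha\beta}(y)=0$.

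We redistribute the pieces so that every $b_{\alpha\beta}(y)$ vanishes. For $|y-n_\beta|\le R_{j+1}$, (\ref{gram}) gives $\lambda\in L^2(N_y)$, of norm at most $C_s/A_{y-n_\beta}$, with $(\lambda,u_{\beta'})=\delta_{\beta\beta'}$ for all $\beta'$. Transfer a multiple of $\lambda$ from $r_{\alpha,y}$ to $r_{\alpha,y'}$, where $y'$ is a neighboring site, and do the same for all translates. This transfers that multiple from $b_{\alpha\beta}(y)$ to $b_{\alpha\beta}(y')$. It affects no pair other than translates and reversals of $(\alpha,\beta)$.

In this way, carry each $b_{\alpha\beta}(y)$ to one site nearest $(n_\alpha+n_\beta)/2$, along a lattice path that follows the straight segment. The total there is zero. By concavity and symmetry, $\Psi_\alpha+\Psi_\beta$ does not decrease along the segment. Hence the new pieces, which still sum to $r_\alpha$, satisfy
\[
\|e^{-\Psi_\alpha}r_{\alpha,y}\|\le\delta_j\exp(Cs^{-1/10}\Xi_j).
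\]

Now move each $r_{\alpha,y}$ to $y$, with $\tau=s^{-1/5}\Xi_j$. For the field $v$ of (\ref{move}), Green's formula reads
\[
\sum_{y'}[v,u_\beta]_{y'}=(r_{\alpha,y},u_\beta)-(r',u_\beta)+(v,1_{\cO}Lu_\beta).
\]
Therefore the new $e_{\alpha\beta}(y)$ equals $b_{\alpha\beta}(y)=0$, up to terms involving $r'$, the values of $v$ on balls $D_{y'}$ with $y'\ne y$, or two small factors. With the weights of (\ref{ind}), these terms and the errors $r'$ total at most
\[
\delta_j\exp(Cs^{-1/10}\Xi_j-\tau)+\delta_j^2e^{C\Lambda\tau}\le\tfrac12\delta_{j+1};
\]
here we used $\delta_{j+1}\ge\delta_je^{-\Xi_j}$. Together with Lemma~\ref{packet}(a), this proves (\ref{ind}) at stage $j+1$.

The corrections are supported in $B(0,R_{j+1}-\frac12)$. They and their sources have norms at most $\delta_j^{1/2}$ with the weight $e^{-\psi}$. They therefore change the constant in (\ref{gram}) by amounts whose sum over $j$ is $o(1)$.

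\emph{The limit.} The fields and their sources converge in $L^2_{\rm loc}$, and the errors tend to zero. This gives (d), (\ref{gram}) and the first part of (a). For large $|x|$, the packets and corrections are bounded locally by $\exp(\Psi+C|\nabla\Psi|)\le e^{\Psi/2}$, which gives the decay. At most $C_s$ packets meet any ball. Thus Lemma~\ref{packet}(b,d) gives admissibility, and Lemma~\ref{packet}(c) and the conditions $K_*U=0$ give the first part of (c). Its second part follows from the choice of $t$.
\end{proof}

\section{Construction of the inclusions}\label{s5}

\subsection{Weak scatterers with prescribed response}

For a constant symmetric matrix $e$ with $I\le e\le2I$, let $\Gamma$ be the Fourier multiplier $qq^T/(q\cdot eq)$, compressed to $L^2$ of the unit ball.

\begin{lemma}\label{synth}
There is a constant $C_0$ with the following property. Let $M\ge2$, and let $T$ be a real symmetric operator with $\|T+\Gamma\|\le\exp(-M^{C_0})$. Let $K$ be a real symmetric form on the vector polynomials of degree at most $M$, with $\|K\|\le\exp(-M^{C_0})$. Then there is a smooth real symmetric matrix field $b$, compactly supported in the ball, such that on these polynomials
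\[
(p,b(I-Tb)^{-1}p')=K(p,p'),
\]
and $\|b\|_{C^k}\le C_k\|K\|^{1/2}\exp((k+1)M^{C_0})$ for all $k\ge0$.
\end{lemma}

\begin{proof}
The symbol $\mm$ denotes numbers $\exp(M^C)$, with $C$ changing from place to place. The usual norms on polynomials of degree $O(M)$ are equivalent up to such factors.

Consider the real matrix polynomials $W(x,x')=W(x',x)^T$ of degree at most $2M$. A symmetric operator $A$ acts on them by linear extension of $\langle A,p(x)p'(x')^T\rangle=(p,Ap')$, and $K$ extends to a functional on them. In the variables $X=(x+x')/2$ and $w=x-x'$, write $W=\sum W_h$, with $W_h$ homogeneous of degree $h$ in $w$. Then $W_h^T=(-1)^hW_h$. For a complex symmetric matrix $\beta$, define the real functional
\[
\sigma_{X,q,\beta}(W)=\sum_{a,j,k,l}\bar\beta_{aj}\beta_{kl}\,W_{al}(X,i\partial_q)\Gamma_{jk}(q).
\]

\emph{Step 1.} We claim that, for $h\ge1$, there are $|X|\le1/2$, $|q|=1$ and $|\beta|\le1$ with $\sigma(W_h)\ge\|W_h\|/\mm$. Fix $X$ with $\|W_h(X,\cdot)\|\ge\|W_h\|/\mm$. A linear change of variables reduces to $e=I$. For a homogeneous polynomial $P$ of degree $h\ge3$ and a unit vector $N$,
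\begin{equation}\label{radon}
\int_{N\cdot q=1}P(\partial)(n\cdot\Gamma n')\,dS=\pm2\pi(h-3)!\,P(N)\big(3(n\cdot N)(n'\cdot N)-n\cdot n'\big).
\end{equation}
Indeed, the tangential derivatives integrate to zero. The integral of $n\cdot\Gamma n'$ over the disk of radius $R$ in $N\cdot q=c$ is a term independent of $c$, plus $\frac\pi2c^2\log(1+R^2/c^2)$ times the last factor in (\ref{radon}). Differentiate in $c$ and let $R\to\infty$.

If $h$ is odd, take $P=n\cdot W_hn'$. By (\ref{radon}) and polarization between $\beta=nn^T$ and $\beta=n'n'^T$, some value of $|\sigma(W_h)|$ is at least $\|W_h\|/\mm$. For $h=1$, apply (\ref{radon}) to $(N\cdot w)^2P$. Replacing $q$ by $-q$ changes the sign.

If $h\ge4$ is even, choose a unit $n$ such that $P=n\cdot W_hn$ has norm at least $\|W_h\|/\mm$, and take $\beta=nn^T$. On the sphere, $f(q)=\sigma(W_h)$ is an even polynomial of degree at most $h+2$, and (\ref{radon}) gives $\sup|f|\ge\|W_h\|/\mm$. For $N$ with $3(n\cdot N)^2=1$, it gives $\int_{S^2}f\,|N\cdot q|^{h-3}=0$. By Bernstein's inequality, $|f|\ge\frac12\sup|f|$ on a cap of radius $c/h$. Thus $\max f\ge\sup|f|/\mm$.

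For $h=2$, apply (\ref{radon}) to $(N\cdot w)P$. Its left side is, up to sign, the integral of $f$ over the great circle normal to $N$. So $f\not\equiv0$, but $f$ has mean zero on a family of great circles that covers an open set. Hence $f$ changes sign, and compactness gives a uniform bound.

\emph{Step 2.} Let $\|W\|=1$ and fix a large $Q=\mm$. Two of the lines $\nu\mapsto\log_Q\|W_h\|-h\nu$ are less than $1$ apart for at most two integers $\nu$. So at some radius $|q|=Q^\nu$, with $0\le\nu\le(2M+1)^2$, one term $\|W_h\||q|^{-h}$ exceeds all the others by the factor $Q$. By Step 1, either $\|W_0\|\ge1/\mm$, or $\sigma(W)\ge1/\mm$ for some $1\le|q|\le\mm$.

By convex separation and Carath\'eodory's theorem, every functional of norm at most $1$ therefore has the form
\begin{equation}\label{rep}
W\longmapsto\langle a,W\rangle-\sum_i\mu_i\sigma_i(W),\qquad0\le\mu_i\le\mm ,
\end{equation}
with at most $CM^6$ terms. Here $a$ is a fixed bump function times a symmetric matrix polynomial of degree at most $2M$ and norm at most $\mm$. Fix such a representation for each coordinate functional and its negative. Taking positive and negative parts of coordinates gives data $a(\ell)$, $\mu_i(\ell)$ that depend continuously on a functional $\ell$ in the unit coordinate cube, with a fixed list of triples $(X_i,q_i,\beta_i)$.

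\emph{Step 3.} Move the $X_i$ slightly, and choose Gevrey bumps $\chi_i$ about them with disjoint supports, radius $1/\mm$ and $\int\chi_i^2=2$. Put
\[
b_i=\Re\Big(\beta_i\Big(\frac{q_i\cdot\nabla}{\sqrt{-1}\,t|q_i|^2}\Big)^{2M+1}\big(\chi_ie^{\sqrt{-1}\,tq_i\cdot x}\big)\Big),\qquad W^t(X,w)=W(X,tw).
\]
Integration by parts gives $\langle b_i,W^t\rangle=0$. Moreover,
\[
\langle b_i\Gamma b_{i'},W^t\rangle=\tfrac12\delta_{ii'}\int\chi_i^2(X)\,\sigma_{X,q_i,\beta_i}(W)\,dX+O(\mm/t)\|W\| .
\]
To check this, split $\Gamma$ smoothly at $|q|\approx t/2$. At lower frequencies, the Fourier transforms of $b_i$ times monomials of degree at most $2M$ are $O(\mm t^{-4M})$, so that part is negligible. The kernel of the other part, multiplied by $W^t$, is the Weyl quantization with parameter $1/t$ of a smooth symbol. This symbol equals $W(X,\sqrt{-1}\,\partial_q)\Gamma$ near $\pm q_i$, and the formula is the leading term of its action on the oscillatory amplitudes.

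Take $b=\kappa\sum\mu_i(\ell)^{1/2}b_i+\kappa^2a(\ell)$. Choose first the displacements and radii small, and then $t=\mm$ large. By the Neumann series and (\ref{rep}), the coordinates of the functional
\[
W\longmapsto\kappa^{-2}\langle b(I-Tb)^{-1},W^t\rangle
\]
differ from those of $\ell$ by at most $\frac14+\mm(\kappa+\|T+\Gamma\|)$. When this is at most $\frac12$, Brouwer's theorem shows that every point of the half cube is attained. The functional $W\mapsto\kappa^{-2}K(W^t)$ lies in the half cube for $\kappa=\mm\|K\|^{1/2}$. The lemma follows for large $C_0$.
\end{proof}

\subsection{Resonant loops}

From now on, $s$ and the data of Proposition~\ref{incl} are fixed, and constants may depend on them. Put
\[
\Omega=\{\phi<\phi_*/2\},\qquad\mathcal Z=B_y\setminus\overline\Omega,\qquad\mathbf 1=1_{\{|x-y|>0.7\rho\}}.
\]
Consider $L-K-\sigma\mathbf 1$ in $B_y$, with perfectly conducting boundary. For small imaginary $\sigma\ne0$, a null field vanishes where $\mathbf 1=1$. It then vanishes outside $D''_y$ by analyticity, and hence identically. By the analytic Fredholm theorem, the operator has an inverse $G_K$ for some real $|\sigma|<1/2$. Fix this $\sigma$, and write $G_\eps=(L_\eps-\sigma\mathbf 1)^{-1}$.

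\begin{lemma}\label{loops}
There are smooth real symmetric $\eps\ge I$, with $\eps-\eps_0$ supported in $\Omega$, for which $G_\eps$ exists and $\|1_{\mathcal Z}(G_\eps-G_K)1_{\mathcal Z}\|$ is arbitrarily small.
\end{lemma}

\begin{proof}
On $\mathcal Z$, the difference $G_K-G_{\eps_0}$ is a norm limit of finite sums of terms $\pm F\otimes F$, with $F=G_{\eps_0}f$ and $f\in L^2(D''_y)$. First change $\eps_0$ to $I$ on a tiny ball in $\Omega$, using a cutoff. The Neumann series converges, and its effect on $\mathcal Z$ tends to zero with the radius. It now suffices to add one term $\pm F\otimes F$ approximately to a current inverse $G$, working in a ball where the permittivity is still $I$.

Let $J_\gamma$ be the unit current along a loop $\gamma$ in this ball. Suppose that $k\in L^2(\mathcal Z)$ is orthogonal to all $GJ_\gamma$. Then $\curl Gk$ vanishes in the ball, and so does $Gk$. A Maxwell field with positive symmetric $C^1$ coefficients that vanishes on an open subset of a connected domain vanishes identically \cite{EY}. So $Gk=0$ in $\Omega$, whence $G_{\eps_0}k=Gk$ and $(F,k)=0$. Thus $F$ is approximated on $\mathcal Z$ by combinations of the $GJ_\gamma$. Approximate the coefficients by rationals, join the loops by arcs traversed in both directions, and perturb. It remains to realize $\tau\,GJ_\gamma\otimes GJ_\gamma$, for one smooth embedded loop and any real $\tau\ne0$.

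In tubular coordinates with transverse variable $w$, set $J=r^{-2}\chi(w/r)\nabla w_1\times\nabla w_2$, where $\chi\ge0$ is a bump of integral $1$. Then $\dv J=0$. Write $J=|J|\mathbf t$ and $d\mu=|J|\,dx$. Near the loop, $G=N+\nabla N\dv+S$. Here $N$ is the positive Dirichlet inverse of $-\Delta-1$ on the small ball, and $S$ has a smooth kernel. Hence
\[
a:=\mathbf t\cdot GJ=\tfrac1{2\pi}\log(1/r)+O(1)
\]
on the tube. Add to the permittivity the smooth nonnegative matrix
\[
b=\frac{|J|\,\mathbf t\mathbf t^T}{(1+\theta)a},\qquad\theta=\Big(\tau\int a\,d\mu\Big)^{-1}.
\]
The equation $E=Gk+GbE$, with $bE=fJ$, becomes
\begin{equation}\label{wire}
(1+\theta)af-\mathbf t\cdot G(fJ)=\mathbf t\cdot Gk\qquad\text{in }L^2(\mu).
\end{equation}
For $\theta=0$, the quadratic form of the left side is
\[
\mathcal F(f)=\tfrac12\iint(f(x)-f(x'))^2\,\mathbf t(x)\cdot(N+S)(x,x')\mathbf t(x')\,d\mu\,d\mu+(\dv fJ,N\dv fJ).
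\]
The kernel in the first term is at least $c/|x-x'|-C$.

We claim that $\mathcal F(f)\to\infty$ as $r\to0$, uniformly over $f$ with $\int f^2d\mu=1$ and $\int af\,d\mu=0$. Otherwise, along a sequence, both $\iint(f(x)-f(x'))^2|x-x'|^{-1}d\mu\,d\mu$ and $\|\dv fJ\|_{H^{-1}}$ are bounded. For $r<h$, the $\mu$-average of $f$ with weight $(h+|x-x'|)^{-1}$ differs from $f$ by $O(|\log h|^{-1/2})$ in $L^2(\mu)$. For fixed $h$, these averages are uniformly Lipschitz. So a subsequence converges strongly to some $f_0\in L^2(\gamma)$, of norm $1$ and mean zero. The distribution $\dv(f_0J_\gamma)$ belongs to $H^{-1}$ and is supported on a set of capacity zero, so it vanishes. Then $f_0$ is constant, a contradiction.

Constants are null vectors of $\mathcal F$, and $\theta a=O(1)$. Thus (\ref{wire}) is uniquely solvable for small $r$. For $k\in L^2(\mathcal Z)$, its solution is $f=\tau(J,Gk)+o(1)\|k\|$. This gives the required term.
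\end{proof}

\subsection{Successive shells}

Let $l_n$ be the frequency of the probe $h_n$. A quantity depending on a large integer $j$ is called \emph{moderate} if it is at most $\exp((\log j)^C)$.

\begin{lemma}\label{jets}
Let $M=\lceil\log^{20}j\rceil$, $\phi_*/2\le\phi(x)\le\phi_*$ and $F=\sum_{l_n\le j^4}c_nu_n$. For large $j$,
\[
\sum|c_n|e^{l_n\phi(x)}\le e^{2M}\mathcal J,\qquad\text{where }\ \mathcal J=\max_{|\nu|\le2M}|\partial^\nu F(x)| .
\]
\end{lemma}

\begin{proof}
Normalize $\sum|c_n|=1$. By (\ref{adm}) and (A), the field $r=\sum c_n(u_n-h_n)$ is holomorphic and uniformly bounded near $\{\phi\le\phi_*\}\setminus B(y,2\beta_0\rho)$. By (\ref{reading}) with $k=0$, it suffices to show that $\mathcal J\ge e^{-M}$.

Suppose not. Taking $k=\lfloor c\min(l_n,M)\rfloor$ in (\ref{reading}) gives
\[
|c_n|e^{l_n\phi(x)}\le Ce^{-c\min(l_n,M)} .
\]
Hence $F_0=r+\sum_{l_n\le M}c_nh_n$ is uniformly bounded on a complex neighborhood, of fixed width, of the connected set $\{\phi\le\phi(x)\}\setminus B(y,2\beta_0\rho)$. The omitted terms are $O(e^{-cM})$ on that set, together with their derivatives of order at most $\sqrt M$. So these derivatives of $F_0$ at $x$ are $O(e^{-cM})$. Taylor's formula and (B) give $\|F\|_{S_y}\le Ce^{-c\sqrt M}$. This contradicts (\ref{adm}), since there are only $O(\log^7j)$ coefficients.
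\end{proof}

\begin{proof}[Proof of Proposition~\ref{incl}]
Let $\vt$ equal $1$ on $B(y,0.6\rho)$ and vanish outside $B(y,0.65\rho)$. Put $k_n=L^\vt u_n$, so that $G_Kk_n=\vt u_n$. Set
\[
t_j=\phi_*(1-1/j),\qquad\Omega_j=\{\phi<t_j\}.
\]
For $j\ge j_0$ we construct permittivities $\eps_j$, equal to $\eps_0$ outside $\Omega_j$. With $G_j=G_{\eps_j}$, the errors $e_n=(G_j-G_K)k_n$ will satisfy
\begin{equation}\label{err}
\|e_n\|_{B_y\setminus\Omega_j}\le e^{-j}e^{l_nt_j}\qquad(l_n\le j^4).
\end{equation}
The increments $\eps_{j+1}-\eps_j$ will be supported in $\mathcal Z$ and satisfy
\begin{equation}\label{incr}
\|\eps_{j+1}-\eps_j\|_{C^k}\le C_ke^{-j/3}\qquad(k\ge0).
\end{equation}
For any $j_0$, Lemma~\ref{loops} provides $\eps_{j_0}$. If $j_0$ is large, (\ref{incr}) and the Neumann series show that all $G_j$ exist, and that $1_{\mathcal Z}G_j1_{\mathcal Z}$ stays as close as we wish to $1_{\mathcal Z}G_K1_{\mathcal Z}$. The constants in the induction step are therefore independent of $j_0$.

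\emph{Step 1: the error as a source in a thin layer.} Put $\delta=e^{-j}$, $t=(2t_j+t_{j+1})/3$ and $\Sigma=\{|\phi-t|\le j^{-5}\}$. Let $\chi$ rise from $0$ to $1$ outward across $\Sigma$, with derivatives polynomially bounded in $j$. For $l_n\le j^4$, set
\[
E_n=e^{-l_nt}G_jk_n,\qquad f_n=e^{-l_nt}L^\chi e_n .
\]
Then $|f_n|/\delta$ is moderate, and $G_jf_n=e^{-l_nt}\chi e_n$. The matrix
\[
S_{nn'}=(f_n,E_{n'})=e^{-(l_n+l_{n'})t}\big((G_j-G_K)k_n,k_{n'}\big)
\]
is symmetric. A \emph{test field} is $w=G_jk$, where $\|k\|=1$ and $k=0$ in $\Omega_{j+1}$. The test fields and the $E_n$ are holomorphic and moderate on the complex $j^{-4}$-neighborhood of $\Sigma$.

If $b$ is added to $\eps_j$, the new value of $e^{-l_nt}(k,e_n)$ is
\begin{equation}\label{goal}
(f_n,w)+(w,b(I-G_jb)^{-1}E_n).
\end{equation}
We will make this $o(\delta)$, uniformly in $w$ and $n$.

\emph{Step 2: localization.} Choose a maximal $j^{-10}$-separated set of points $x$ in the connected layer $\Sigma$. Join them by a rooted tree with edges of length at most $3j^{-10}$. Split $f_n=\sum_xf_{n,x}$ according to the nearest point.

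By Lemma~\ref{jets} and (\ref{err}), there are functionals $\lambda_{n,x}$ on $2M$-jets at $x$, of moderate norm, with $\lambda_{n,x}(E_{n'})=\delta_{nn'}$. Let $S^x_{nn'}$ be the sum of $(f_{n,x'},E_{n'})$ over the subtree rooted at $x$. Define functionals
\[
g_{n,x}=f_{n,x}-\sum_{n'}S^x_{nn'}\lambda_{n',x}+\sum_{x'\text{ child of }x}\ \sum_{n'}S^{x'}_{nn'}\lambda_{n',x'} .
\]
They annihilate every $E_{n'}$, and $\sum_xg_{n,x}=f_n-\sum_{n'}S_{nn'}\lambda_{n',\rm root}$. Put
\[
K_x=\sum_n(g_{n,x}\otimes\lambda_{n,x}+\lambda_{n,x}\otimes g_{n,x}),
\]
and at the root add $\sum S_{nn'}\lambda_{n,x}\otimes\lambda_{n',x}$. These forms are symmetric, and
\[
\sum_xK_x(w,E_n)=(f_n,w).
\]
With respect to the supremum norm on the complex ball of radius $4j^{-10}$ about $x$, the norm of $K_x/\delta$ is moderate. Replace the arguments of $K_x$ by their Taylor polynomials at $x$ of degree $M_1$. If $M_1$ is a sufficiently high power of $\log j$, the last identity still holds up to $o(\delta)$.

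\emph{Step 3: realization.} Fix $\theta>0$ with $C_0\theta<1-\theta$, and put $r=\exp(-j^{1-\theta})$ and $M_2=\lceil3j^\theta\rceil$. We claim that the compression of $G_j$ to $B(x,r)$ is $-\Gamma+O(r^{1/2})$, where $e=\eps_0(x)$.

Let $f\in L^2(B(x,r))$ have norm $1$, and let $F$ be $G_jf$ cut off at radius $R=r^{1/2}$. The equation and the energy estimate give
\[
\|\curl F\|\le C/R,\qquad\dv(eF+f-(e-\eps_0)F)=O(1/R)\ \text{ in }L^2 .
\]
Thus, with $\Gamma$ acting on $\RR^3$, $F=-\Gamma f+\Gamma(e-\eps_0)F+F_1$ and $\|F_1\|_{L^6}\le C/R$. On $B(x,r)$ the last two terms have norm $O(R+r/R)$. This proves the claim.

On polynomials of degree $M_2$ with the $L^2(B(x,r))$ norm, the norm of $K_x$ is at most a moderate multiple of $\delta r^{-3-2M_1}C^{M_2}$, and so at most $\delta^{0.9}$. Apply Lemma~\ref{synth} after rescaling. It gives $b_x$, supported in $B(x,r)$, such that $T_x=b_x(I-G_jb_x)^{-1}$ equals $-K_x$ on these polynomials. Its $C^k$ norm is at most $C_k\delta^{0.4}r^{-2k}$. Thus $\eps_{j+1}=\eps_j+b$, with $b=\sum b_x$, satisfies (\ref{incr}).

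Since $r^{M_2}\le\delta^3$, a function that is holomorphic and moderate on a ball of radius $cj^{-10}$ about $x$ has Taylor remainder $O(\delta^2)$ of degree $M_2$ on $B(x,r)$. So $(w,T_xE_n)=-K_x(w,E_n)+O(\delta^{3/2})$. For the same reason, $T_x$ pairs any two such functions with a value $O(\delta^{0.8})$.

Expand
\[
b(I-G_jb)^{-1}=\sum_xT_x+\sum_{x\ne x'}T_xG_jT_{x'}+\cdots .
\]
A source in $B(x,j^{-10}/3)$ produces a solution of $LE=0$ in $B(x',j^{-10}/3)$. By symmetry of $G_j$ and (A), the operator $G_jT_{x'}$ therefore maps bounded holomorphic functions near $x'$ to those near $x$, with norm $O(\delta^{0.8})$. There are at most $j^C$ points, so the terms with two or more factors contribute $O(\delta^{3/2})$ to (\ref{goal}). Hence (\ref{goal}) is $o(\delta)$. This proves (\ref{err}) at step $j+1$ for $l_n\le j^4$.

\emph{Step 4: the new fields.} Let $j^4<l_n\le(j+1)^4$. Let $\chi'$ rise from $0$ to $1$ across the layer $|\phi-(t_j+2t_{j+1})/3|\le j^{-5}$. Outside $\Omega_{j+1}$, the error is $-G_{j+1}L^{\chi'}u_n$. Its norm is at most a moderate multiple of $e^{l_nt_{j+1}-cj^2}$. This completes the induction.

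\emph{Step 5: the limit.} By (\ref{incr}), $\eps_j\to\eps$ in $C^\infty$, with $\eps\ge I/2$, and $G_j\to G_\eps$ in norm. For each fixed $n$, (\ref{err}) gives $G_\eps k_n=\vt u_n$ on $\{\phi>\phi_*\}$. The fields $G_\eps k_n+(1-\vt)u_n$ prove (a).

For (b), put $k=L^\vt E$. Then $\vt E=G_\eps k$ and $\|k\|\le C\|E\|_{B^o}$. Let $\vt_1$ vanish on $B(y,\rho/2)$ and equal $1$ on $B^o$, and set
\[
F=(1-\vt)E+G_Kk-\vt_1(G_K-G_\eps)k .
\]
Then $F=E$ on $B^o$, and $(L-K)F=-L^{\vt_1}(G_K-G_\eps)k$. By interior estimates, this source has norm at most $C\|1_{\mathcal Z}(G_K-G_\eps)1_{\mathcal Z}\|\,\|k\|$. It is at most $\eta\|E\|_{B^o}$ if $j_0$ is large and the initial approximation is close enough. The remaining bounds follow from the boundedness of $G_K$ and $G_\eps$.
\end{proof}

\end{document}
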